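# Divisible convex sets with isolated flats of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge3$ and $2\le k\le n-1$ we construct a closed properly convex projective $n$-manifold with Zariski dense holonomy whose fundamental group is hyperbolic relative to free abelian subgroups, the largest of rank exactly $k$. This answers a question of Blayac and Viaggi. It also gives properly embedded simplices of codimension one, and diagonalizable generalized cusps, in every dimension.

## 1. Introduction

A properly convex open set $\Omega\subset\mathbb{RP}^n$ is *divided* by a discrete projective group $\Gamma$ if $\Gamma$ preserves $\Omega$ and $\Omega/\Gamma$ is compact. It is *irreducible* if its cone is not a direct sum of two cones. A *flat* is a properly embedded simplex of dimension at least $2$, that is, a section of $\Omega$ by a projective subspace which is such a simplex.

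### Previous results

The following was known about flats in irreducible, non-symmetric divisible convex sets.

- Benoist [Be2] used reflection groups to construct examples with $\Gamma$ hyperbolic relative to virtually $\mathbb Z^{n-1}$ subgroups, for $3\le n\le7$. Further examples with virtually abelian peripheral subgroups are due to Ballas–Danciger–Lee [BDL] for $n=3$ and to Choi–Lee–Marquis [CLM1, CLM2] for $n\le 8$. See [RSS] for a recent account.
- Blayac and Viaggi [BV] constructed examples containing flats for every $n\ge3$. Their peripheral subgroups are $\mathbb Z\times\Theta$, with $\Theta$ a uniform lattice in $\mathrm{SO}(n-2,1)$. These are abelian only for $n=3$, and they never contain $\mathbb Z^3$.
- Bobb [Bo1] realized, in every dimension, all the generalized cusp types of Ballas–Cooper–Leitner [BCL] except the diagonalizable one.

Blayac and Viaggi ask [BV, Question 1.4 of the arXiv version]:

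> Is there, for every $n>6$, an irreducible divisible convex set in $\mathbb{RP}^n$, non-symmetric and not strictly convex, whose group is hyperbolic relative to *abelian* subgroups?

To my knowledge it was also unknown whether flats in irreducible non-symmetric examples can have arbitrarily large dimension.

### New results

**Theorem.** *Let $n\ge3$ and $2\le k\le n-1$. There is a properly convex open set $\Omega\subset\mathbb{RP}^n$, divided by a torsion-free group $\Gamma<\mathrm{SL}_{n+1}\big(\mathbb Z[\frac{1+\sqrt5}2]\big)$, with the following properties.*

1. *$\Omega$ is irreducible and non-symmetric, and $\Gamma$ is Zariski dense in $\mathrm{SL}_{n+1}(\mathbb R)$.*
2. *The maximal flats of $\Omega$ form a locally finite family, and the largest dimension of a flat is exactly $k$.*
3. *There are finitely many orbits of maximal flats. The stabilizer of a maximal flat $S$ is isomorphic to $\mathbb Z^{\dim S}$ and acts cocompactly on $S$. The group $\Gamma$ is hyperbolic relative to these stabilizers.*

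This answers the question affirmatively. For $k=2$ all peripheral subgroups are $\mathbb Z^2$. For $k>2$ we do not claim that they all have the same rank.

By Bobb's decomposition theorem [Bo2], the codimension-one flats of an irreducible divisible convex set project to finitely many disjoint virtual tori. If there are any, their complement consists of cusped convex projective manifolds with diagonalizable cusps. The case $k=n-1$ therefore gives:

**Corollary.** *For every $n\ge3$ there is a closed properly convex $n$-manifold with Zariski dense holonomy that contains an embedded totally geodesic $(n-1)$-torus. Cutting along all such tori gives convex projective manifolds whose ends are cusps of diagonalizable type.*

### Method

We start from the idea of Kapovich [Ka]: glue convex hyperbolic pieces with corners, and absorb the wrong cone angles by projective bending [JM] along several walls through each corner. In [Ka] the corners are disjoint, and each imposes one equation on a product of $2\times2$ matrices. We need corners of high codimension, so we make the equations additive.

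Bending along $\ker\ell$ changes a Lorentzian form $q$ to $q+c\ell^2$. A bent manifold can therefore be described by a $C^1$ piecewise quadratic function, and terms $c\ell^2$ can be added in any order.

We use a piecewise quadratic analogue of $-x^2\sum_a\log(y_a/x)$, which is invariant under a diagonal group $\mathbb Z^k$. It has infinitely many orbits of pieces, but only finitely many survive when we minimize over the auxiliary variable $x$. We close these pieces up arithmetically. Walls are controlled by a congruence argument of the kind introduced by Millson [Mi] and used by Charney and Davis [CD]. Convexity comes from Koszul's criterion.

## 2. Cells and walls

A quadratic form is *Lorentzian* if it is nondegenerate with exactly one negative square. We write $Q(v,w)$ for the polarization of $Q$, and $\langle\cdot,\cdot\rangle_Q$ for the dual form on covectors.

### The model forms

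Put
$$\lambda=\tfrac{1+\sqrt5}2,\qquad \theta=\lambda^{-3},\qquad \mathcal O=\mathbb Z[\lambda].$$
Then $\lambda$ is a unit and $\lambda^{-1}+\lambda^{-2}=1$. A bar denotes Galois conjugation, so $\bar\lambda=-\lambda^{-1}$. *Integral* means having matrix entries in $\mathcal O$.

Let $E=\mathbb R^{n+2}$, with coordinates $x,y_0,\dots,y_k$ and $z=(z_1,\dots,z_{n-k})$. Let $e$ be the basis vector in the $x$-direction, and let $\pi:E\to V=E/\mathbb Re$ be the projection. The indices $a\in\{0,\dots,k\}$ are called *colours*.

Fix $\kappa\in\mathcal O$ with
$$\lambda^{-2}<\frac{\kappa}{k+1}<\lambda^{-1},\qquad \bar\kappa<-(k+1)(\theta^{-2}+2).$$
Such a $\kappa$ exists. Indeed, $\mathcal O$ is dense in $\mathbb R$, and adding $\lambda^{-j}$ with $j$ large and odd barely moves $\kappa$ while decreasing $\bar\kappa$ by $\lambda^j$.

For $m\in\mathbb Z^{k+1}$ and $j\in\mathbb Z$, put $h(m)=\sum_a m_a$, $r_m=\kappa+\theta h(m)$, and
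$$Q_m=\sum_{a=0}^k(\lambda^{-m_a}y_a-x)^2+|z|^2-r_mx^2,\qquad \ell_{a,j}=\lambda^{2-j}y_a-x .$$
Let $\varepsilon_a$ be the basis vectors of $\mathbb Z^{k+1}$. Expanding, and using $\lambda^2=\lambda+1$, gives
$$Q_{m+\varepsilon_a}=Q_m-\theta\,\ell_{a,m_a+1}^2, \tag{1}$$
$$\ell_{a,j+1}=\lambda^{-1}\ell_{a,j}-\lambda^{-2}x. \tag{2}$$
Writing $Y_a=\lambda^{-m_a}y_a$, we also have
$$Q_m(e,\cdot)=(k+1-r_m)x-\sum_aY_a. \tag{3}$$

Let $I=\{m:0<r_m<k+1\}$. For $m\in I$, the form $Q_m$ is Lorentzian and $Q_m(e)>0$. Moreover $|h(m)|<(k+1)/\theta$, so
$$\bar r_m<-2(k+1). \tag{4}$$
In particular $\bar Q_m$ is positive definite.

The *labels* of $m$ are the covector $x$ and, for each colour $a$, the *lower* label $\ell_{a,m_a}$ and the *upper* label $\ell_{a,m_a+1}$. These last two vanish where $Y_a/x=\lambda^{-2}$ and $Y_a/x=\lambda^{-1}$, respectively.

For $t\in\mathbb Z^{k+1}$ with $h(t)=0$, let $d_t\in\mathrm{SL}_{n+2}(\mathcal O)$ multiply each $y_a$ by $\lambda^{t_a}$ and fix the other coordinates. It carries $Q_m$ and its labels to $Q_{m+t}$ and its labels. Hence, for $m\in I$ and labels $\alpha,\beta$ of $m$, the numbers
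$$\det Q_m,\qquad Q_m(e),\qquad \langle\alpha,\beta\rangle_{Q_m}$$
take only finitely many values.

### Cells and marks

Let $N\ge3$ be an integer, to be chosen large. The constants $D_0$, $D_1$ and $N(D)$ below do not depend on $N$.

A **cell** is a pair $c=(m,Q)$, where $m\in I$ and $Q$ is an integral Lorentzian form on $E$ such that $\bar Q$ is positive definite and
$$Q\equiv Q_m \pmod N,\qquad \det Q=\det Q_m,\qquad Q(e)=Q_m(e).$$

Let $\alpha$ be a label of $m$. A **mark** of $c$ with label $\alpha$ is an integral covector $\xi$ such that
$$\xi\equiv\alpha\pmod N,\qquad \xi(e)=\alpha(e),\qquad \langle\xi,\xi\rangle_Q=\langle\alpha,\alpha\rangle_{Q_m}.$$
The labels are distinct modulo $N$, so $\xi$ determines $\alpha$. A mark with label $x$ is a **centre**. Every other mark has a colour.

We use three further terms.

- Marks $\xi,\eta$ with labels $\alpha,\beta$ are **compatible** if $\langle\xi,\eta\rangle_Q=\langle\alpha,\beta\rangle_{Q_m}$.
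- A **chart** of $c$ is a map $g\in\mathrm{GL}(E)$ with $Q=Q_m\circ g$ and $ge=e$. It is *adapted* to a mark $\xi$ with label $\alpha$ if $\xi=\alpha\circ g$. Charts have determinant $\pm1$.
- If $Q(v)<0$, the **size** of $\xi$ at $v$ is $|\xi(v)|/\sqrt{-Q(v)}$.

**Lemma 1.**

(a) *Any family of pairwise compatible marks has a common adapted chart. In particular, compatible marks with the same label are equal.*

(b) *Suppose two of the three labels $x,\ell_{a,m_a},\ell_{a,m_a+1}$ are carried by compatible marks. Then relation (2), applied to these marks, defines a mark with the third label. It is compatible with every mark that is compatible with the first two.*

*Proof.* (a) Identify covectors with vectors using $Q$, respectively $Q_m$. The marks together with $e$ have the same Gram matrix as their labels together with $e$. The conjugate forms are definite, so every subspace defined over $\mathbb Q(\sqrt5)$ is nondegenerate. The linear relations in either family are therefore given by the kernel of the Gram matrix. So the correspondence defines an isometry between the two spans, and this extends to $E$ by Witt's theorem.

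(b) All coefficients in (2) are units, so the third covector is integral and satisfies the required congruence. Its norm and its value on $e$ can be read off in a chart. The last assertion follows by linearity. ∎

**Lemma 2.** *Let $D\ge0$.*

(a) *In a given cell, only finitely many marks have size at most $D$ at some point of a given compact subset of $\{Q<0\}$.*

(b) *There is $N(D)$ such that, if $N\ge N(D)$, any two marks of a cell that have size at most $D$ at a common vector are compatible.*

*Proof.* If $Q(v)=-1$, the form $\langle\xi,\eta\rangle_Q+2\xi(v)\eta(v)$ is positive definite. Marks of size at most $D$ at $v$ have bounded norm for this form. Their conjugates have bounded norm for the dual of $\bar Q$. Since $\mathcal O$ is a lattice in $\mathbb R^2$, part (a) follows.

For (b), consider
$$\mu=\det Q_m\cdot\big(\langle\xi,\eta\rangle_Q-\langle\alpha,\beta\rangle_{Q_m}\big).$$
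The adjugate matrices of $Q$ and $Q_m$ are congruent modulo $N$, so $\mu\in N\mathcal O$. By Cauchy–Schwarz, $|\mu|$ and $|\bar\mu|$ are bounded in terms of $D$, independently of the cell and of $N$. A nonzero element of $N\mathcal O$ satisfies $|\mu\bar\mu|\ge N^2$. Hence $\mu=0$ for large $N$. ∎

A centre $\xi$ satisfies $\langle\xi,\xi\rangle_Q=-1/r_m<0$. At the vector dual to $\xi$, the sizes of the marks compatible with $\xi$ belong to a fixed finite set. Let $D_0\ge3$ bound this set, and **assume from now on that $N\ge N(D_0)$**. Then
$$\text{the marks compatible with a given centre are pairwise compatible.} \tag{5}$$

### Crossing a wall

For a cell $c=(m,Q)$, put
$$H_c=\{v\in E: Q(v)<0,\ Q(v,e)=0\}.$$
This is a union of two opposite convex cones over hyperbolic $n$-space. A **wall** of $c$ is a nonempty set $H_c\cap\ker\xi$, where $\xi$ is a coloured mark. We also call $\xi$ itself a wall. By Lemma 2(a), the walls are locally finite in $H_c$.

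Let $\xi$ be a wall of colour $a$. Put $s=1$ if its label is upper and $s=-1$ if its label is lower. *Crossing* $\xi$ produces
$$c^\xi=(m+s\varepsilon_a,\ Q-s\theta\xi^2).$$

**Lemma 3.**

(a) *$c^\xi$ is a cell, and $H_{c^\xi}\cap\ker\xi=H_c\cap\ker\xi$.*

(b) *A chart of $c$ adapted to $\xi$ is a chart of $c^\xi$. Consider a family of pairwise compatible marks of $c$ that contains $\xi$ and no other mark of colour $a$. It is also a family of pairwise compatible marks of $c^\xi$, with the same labels. In particular $(c^\xi)^\xi=c$.*

*Proof.* Write $c^\xi=(m',Q')$, and let $g$ be a chart adapted to $\xi$. By (1), $Q'=Q_{m'}\circ g$ and $Q'\equiv Q_{m'}\pmod N$. So $Q'$ has the right determinant and the right value on $e$.

For $v\in\ker\xi$ we have $Q'(v,\cdot)=Q(v,\cdot)$, which gives the equality in (a). Take $v$ in the wall. Since $Q'(v)<0$, we have $r_{m'}>0$, and so $Q'$ is Lorentzian. Since $e$ is orthogonal to $v$, we get $Q'(e)>0$. Thus $m'\in I$. Finally, $\bar Q'$ is positive definite on the hyperplane $\ker\bar\xi$ and has positive determinant, so it is positive definite.

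For (b), use a chart adapted to the whole family. All the labels involved are also labels of $m'$. ∎

**Lemma 4.** *The walls through a point $v\in H_c$ are pairwise compatible, have distinct colours, and are linearly independent as covectors on $e^\perp$.*

*Proof.* They have size $0$ at $v$, so they are compatible, and we may work in an adapted chart. If two of them had the same colour, (2) would give $x(v)=0$. This is impossible, because $Q_m\ge0$ on $\ker x$.

Up to scalars the walls are therefore $Y_a-\tau_ax$, with distinct colours $a$ and $\tau_a\in\{\lambda^{-2},\lambda^{-1}\}$. These covectors are independent on $E$. By (3), they can be dependent on $e^\perp$ only if all colours occur and $r_m=\sum_a(1-\tau_a)$. That would give $\bar r_m\ge-\lambda(k+1)$, contrary to (4). ∎

## 3. The closed convex projective manifold

A **tile** is a pair $(c,P)$, where $c$ is a cell and $P$ is the closure in $H_c$ of a component of the complement of the walls. Each $P$ is a convex cone.

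Suppose $P$ has a facet in the wall $\xi$. By Lemmas 3 and 4, the other walls of $c$ and of $c^\xi$ have the same traces on this wall. So there is a unique tile $(c^\xi,P')$ that has the same facet and on which $\xi$ has the opposite sign. Glue $P$ to $P'$ along this facet by the identity.

Let $X$ be the space obtained from the disjoint union of all tiles by these gluings. A point $p\in X$ determines a vector $\hat p\in E$. Define
$$\operatorname{dev}(p)=\pi(\hat p),\qquad f(p)=Q(\hat p)<0,$$
where $Q$ is the form of any tile containing $p$. On a tile of the cell $c$ we have $f=q_c\circ\operatorname{dev}$, where
$$q_c(\pi w)=Q(w)-\frac{Q(w,e)^2}{Q(e)}$$
is a Lorentzian form on $V$.

**Proposition 5.** *$X$ is a Hausdorff manifold, the tiles are locally finite in $X$, and $\operatorname{dev}:X\to V$ is a local homeomorphism. In the resulting affine structure, $f$ is $C^1$.*

*Proof.* Let $p$ be represented by $v\in P$. Let $\xi_1,\dots,\xi_d$ be the walls through $v$, with signs $s_i$ as above, and let $\sigma_i$ be the sign of $\xi_i$ on $P$.

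Let $J\subset\{1,\dots,d\}$. By Lemmas 3 and 4, crossing the walls indexed by $J$, in any order, gives a cell $c^J$ with form
$$Q^J=Q-\theta\sum_{i\in J}s_i\xi_i^2 .$$
Its walls through $v$ are again $\xi_1,\dots,\xi_d$. Hence exactly $2^d$ tiles contain $p$, one for each $J$. Near $v$, the tile of $c^J$ is $H_{c^J}\cap R_J$, where
$$R_J=\{\sigma_i\xi_i\le0\text{ for }i\in J,\ \ \sigma_i\xi_i\ge0\text{ for }i\notin J\}\subset E.$$

Consider the $C^1$ function
$$F=Q-\theta\sum_i s_i\max(0,-\sigma_i\xi_i)^2$$
on $E$. It equals $Q^J$ on $R_J$, and $\partial_eQ^J=2Q^J(e,\cdot)$. So the map $p'\mapsto\hat p'$ identifies a neighbourhood of $p$ with a neighbourhood of $v$ in $\{\partial_eF=0\}$.

On each line parallel to $e$, the function $\partial_eF$ is continuous and piecewise affine, with slopes $2Q^J(e)>0$. It therefore has a unique zero, which depends continuously on the line. Thus $\pi$ maps $\{\partial_eF=0\}$ homeomorphically onto $V$.

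In this chart, $df$ is given on each tile by $dF$ at the corresponding point of $\{\partial_eF=0\}$. Since $dF$ is continuous, $f$ is $C^1$.

Finally, points with different vectors $\hat p$ are separated by continuity. Distinct points with the same vector lie in disjoint sets of tiles, so they have disjoint small neighbourhoods of the above form. ∎

Let $G$ be the group of pairs $(\gamma,t)\in\mathrm{SL}_{n+2}(\mathcal O)\times\mathbb Z^{k+1}$ with
$$h(t)=0,\qquad \gamma e=e,\qquad \gamma\equiv d_t\pmod N.$$
It acts on cells by $(m,Q)\mapsto(m+t,Q\circ\gamma^{-1})$, and hence on marks, tiles and $X$. The action preserves $f$ and commutes with positive dilations. The map $\operatorname{dev}$ is equivariant for the induced representation $G\to\mathrm{SL}(V)$, whose matrices are integral.

**Proposition 6.** *$G$ acts freely, properly discontinuously and cocompactly on $X/\mathbb R_{>0}$.*

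*Proof.* We use two results of Borel and Harish-Chandra [BHC], after restriction of scalars to $\mathbb Q$.

- The integral points of a closed orbit, in a rational representation of a reductive group, form finitely many orbits under the arithmetic group.
- Arithmetic subgroups of the special orthogonal group of an anisotropic form are cocompact.

Fix $m\in I$. The pairs $(Q,u)$ with $\det Q=\det Q_m$ and $Q(u)=Q_m(e)$ form a single closed orbit of $\mathrm{SL}_{n+2}(\mathbb C)$. By the first result, the forms of the cells $(m,Q)$ lie in finitely many orbits of the stabilizer of $e$ in $\mathrm{SL}_{n+2}(\mathcal O)$. The same then holds for its congruence subgroup of level $N$. Since $h$ takes finitely many values on $I$, the group $G$ has finitely many orbits of cells.

The stabilizer of a cell is an arithmetic subgroup of $\mathrm{SO}(Q|_{e^\perp})$. As $\bar Q$ is definite, it acts properly and cocompactly on $H_c/\mathbb R_{>0}$. So there are finitely many orbits of tiles, and the stabilizer of a tile acts properly and cocompactly on its set of rays.

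The tiles are locally finite, so the action of $G$ is proper and cocompact. It is free because $G$ is torsion-free, by Minkowski's lemma and $N\ge3$. ∎

Let $v_0\in E$ be given by $x=1$, $y_a=1-\kappa/(k+1)$ for all $a$, and $z=0$. By (3), $Q_0(v_0,e)=0$, and then $Q_0(v_0)=-\sum_a y_a(1-y_a)<0$. Choose a tile of the cell $(0,Q_0)$ containing $v_0$. Let $X_0$ be the component of $X$ containing this tile, and let $\Gamma$ be the stabilizer of $X_0$ in $G$.

**Proposition 7.** *The map $\operatorname{dev}$ identifies $X_0$ with a properly convex open cone $C\subset V$. The group $\Gamma$ embeds in $\mathrm{SL}(V)$ and divides $\Omega=\mathbb P(C)$. The function $\varphi=\sqrt{-f}$ is concave on $C$ and tends to $0$ at every point of $\partial C$.*

*Proof.* Koszul's theorem [Ko] states the following. If a closed connected affine manifold carries a closed $1$-form with positive definite covariant derivative, then its developing map is a diffeomorphism onto a convex open set containing no line. We apply it to the closed affine manifold $X_0/(\Gamma\times2^{\mathbb Z})$.

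The function $u=-\log(-f)$ is $C^1$, and $du$ descends to the quotient. On a tile, its Hessian at $p$ in the direction $w$ is
$$\frac{2}{|q_c(p)|}\Big(q_c(w)+\frac{2q_c(p,w)^2}{|q_c(p)|}\Big),$$
which is positive definite. Hence $u$ is locally uniformly convex.

To smooth $u$, take a finite affine atlas of the quotient with a partition of unity $(\rho_i)$, and let $u_i$ be a mollification of $u$ in the $i$-th chart. As the mollification parameter tends to $0$, we have $u_i\to u$ in $C^1$ on the support of $\rho_i$, while the Hessians of the $u_i$ keep a positive lower bound.

Put $\tilde u=u+\sum\rho_i(u_i-u)$. Locally $\tilde u=\sum\rho_iu_i$, so $\tilde u$ is smooth. Because $\sum\rho_i=1$, its Hessian is $\sum\rho_i\operatorname{Hess}u_i+o(1)$. So Koszul's theorem applies to $d\tilde u$.

The developing map of the universal cover is thus injective, and it factors through $X_0$. So $\operatorname{dev}$ is injective on $X_0$. Its image is invariant under dilations, hence is a properly convex cone. The statement about $\Gamma$ now follows from Proposition 6.

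The function $\varphi$ is $C^1$ and is concave on each tile, so it is concave. The characteristic function $\chi(p)=\int_{C^*}\exp(-\psi(p))\,d\psi$ is $\Gamma$-invariant, is homogeneous of degree $-(n+1)$, and tends to infinity at $\partial C$ [Vi]. By cocompactness $\varphi^{n+1}\chi$ is bounded, so $\varphi\to0$ at $\partial C$. ∎

From now on we identify $X_0$ with $C$. The size of a covector $\xi$ at $p\in C$ is $|\xi(\hat p)|/\varphi(p)$, which is continuous in $p$.

We will use one consequence of the local description in Proposition 5 repeatedly. Any two tiles meeting a compact segment of $C$ are joined by a finite sequence of wall crossings, each of which takes place at a point of that segment.

## 4. Standard flats

Let $(c,P)$ be a tile of $C$, with $c=(m,Q)$, and let $\xi$ be a centre of $c$. By (5), there is a chart $g$ adapted to all the marks compatible with $\xi$. Let $B$ be the set of colours of these marks. By Lemma 1(b), both labels of each colour in $B$ occur.

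In this section $x,y_a,z$ denote the coordinates of $g\hat p$. Thus $x=\xi(\hat p)$. Since $ge=e$, the functions $y_a$ and $z$ are linear coordinates on $V$. On $P$ the function $x$ does not vanish, and we put
$$t_a=Y_a/x=\lambda^{-m_a}y_a/x.$$

For $a\in B$, the tile $P$ lies in exactly one of the three regions
$$t_a\le\lambda^{-2},\qquad \lambda^{-2}\le t_a\le\lambda^{-1},\qquad t_a\ge\lambda^{-1}.$$
Let $A\subset B$ be the set of colours for which $P$ lies in the middle region. Define
$$U=\{y_b=0\text{ for all }b\notin A,\ \ z=0\}\subset V.$$

The subspace $U$ depends only on $(c,P,\xi)$. Indeed, it is spanned by the projections of the vectors $Q$-dual to $Y_a-x$ for $a\in A$, and these covectors are determined by the marks.

**Lemma 8.** *Suppose $N\ge N(D)$. Consider a segment in $C$ that starts in $P$ and along which $\xi$ has size at most $D$. Let $(c',P')$, with $c'=(m',Q')$, be any tile meeting it. Then:*

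- *$\xi$ is a centre of $c'$, and $g$ is a chart of $c'$ adapted to all marks compatible with $\xi$;*
- *$(c',P',\xi)$ determines the same $B$, $A$ and $U$;*
- *$|m'_b-m_b|\le1$ for every $b\notin A$.*

*Proof.* We argue one crossing at a time. A wall crossed at a point of the segment is compatible with $\xi$ by Lemma 2(b), so its colour $a$ lies in $B$.

By Lemma 3, the chart $g$, the centre $\xi$, the crossed mark, and the marks of the other colours compatible with $\xi$ all persist. Lemma 1(b) supplies the second mark of colour $a$. So $B$ does not shrink, and considering the reverse crossing shows that it does not grow. By (5) and Lemma 1(a), there are no further marks compatible with $\xi$.

For a colour $b\ne a$ in $B$, the region is unchanged, because the common facet is not contained in a wall of colour $b$.

Suppose the crossed wall has label $\ell_{a,j}$, so that it is given by $y_a/x=\lambda^{j-2}$. The middle region lies below this wall when $m_a=j-1$, and above it when $m_a=j$. The two glued tiles lie on opposite sides of the wall. So either both are in their middle regions or neither is. Hence $A$, and with it $U$, is unchanged.

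If neither is in its middle region, the new tile is in an outer region for the colour $a$. That region meets only one of the two hyperplanes of colour $a$, namely the one just crossed. The next crossing of colour $a$ therefore restores the previous value of $m_a$. Colours outside $B$ are never crossed. This proves the last assertion. ∎

**Lemma 9.** *If $P$ meets $U$, then $C\cap U$ is a simplicial cone of dimension $|A|$, and $\xi$ has size less than $3$ on it.*

*Proof.* At a point of $P\cap U$, equation (3) gives $(k+1-r_m)x=\sum_aY_a$. Therefore
$$\varphi^2=x\sum_aY_a-\sum_aY_a^2=x^2\sum_{a\in A}t_a(1-t_a).$$
In particular $A$ is nonempty. Since $t(1-t)\ge\theta$ on $[\lambda^{-2},\lambda^{-1}]$, we get
$$\theta x^2\le\varphi^2\le(k+1)x^2. \tag{6}$$
So the size of $\xi$ at this point is at most $\theta^{-1/2}<3$.

By Lemma 8 with $D=3$, the same computation is valid along any segment of $C\cap U$ that starts at this point and on which the size stays at most $3$. By continuity the size never reaches $3$. So (6) and the conclusions of Lemma 8 hold on all of $C\cap U$.

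Thus $x$ has a constant sign $\epsilon$ on $C\cap U$, and $C\cap U$ lies in the orthant $\{\epsilon y_a>0\text{ for }a\in A\}$ of $U$. On the tiles meeting $C\cap U$, the sum
$$\sum_{a\in A}m_a=h(m)-\sum_{b\notin A}m_b$$
is bounded. By (6), the product $\prod_{a\in A}|y_a|$ is therefore comparable to $\varphi^{|A|}$.

By Proposition 7, this product tends to $0$ at the relative boundary of $C\cap U$. So $C\cap U$ is open and closed in the orthant, and hence equals it. ∎

When $P$ meets $U$ and $|A|\ge3$, we call $\mathbb P(C\cap U)$ a **standard flat**.

**Corollary 10.** *The standard flats form a locally finite family. They have dimension at most $k$, and one of them has dimension $k$.*

*Proof.* Let $L\subset C$ be compact. By Lemmas 8 and 9, a standard flat whose cone meets $L$ is determined by a tile meeting $L$ and a centre of size less than $3$ at a point of $L$ in that tile. There are finitely many such pairs, by Proposition 5 and Lemma 2(a). The dimension of the flat is $|A|-1\le k$.

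For the chosen tile containing $v_0$, take $\xi=x$ and $g=\mathrm{id}$. All labels are marks compatible with $x$. At $v_0$ we have $t_a=1-\kappa/(k+1)\in(\lambda^{-2},\lambda^{-1})$ for every $a$. So $A=\{0,\dots,k\}$ and $\pi(v_0)\in U$. ∎

## 5. Every flat lies in a standard flat

**Proposition 11.** *There is $D_1$ such that the following holds whenever $N\ge D_1$. Suppose $p\in C$ lies in a $3$-dimensional subspace $W$ for which $C\cap W$ is a simplicial cone. Then the cell of any tile containing $p$ has a centre of size at most $D_1$ at $p$.*

*Proof.* Suppose not. Then there are levels $N_i\to\infty$ and corresponding data $C_i,\varphi_i,p_i,W_i,c_i$ such that $c_i$ has no centre of size at most $i$ at $p_i$. We will obtain a triangle whose boundary lies in finitely many Lorentzian light cones, which is impossible.

*Step 1: normalization.* Scale so that $\varphi_i(p_i)=1$, and pass to a subsequence on which $h(m)$ is constant. By Witt's theorem, we can change coordinates for each $i$ by a real matrix of determinant $\pm1$ fixing $e$, so that all the $c_i$ have the same form $Q$ and all the $\hat p_i$ coincide. Write $p$ for the common point $p_i$. Boundedness will refer to these coordinates. The centres of the $c_i$ have no bounded subsequence.

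The determinants of cell forms lie in a finite set of nonzero numbers, and their values on $e$ lie in a finite set of positive numbers. So any limit of cell forms is Lorentzian and positive on $e$. For a sequence of cells of levels $N_i$ with bounded forms, Lemma 2 and its proof then give:

(i) two bounded sequences of marks are compatible for large $i$;

(ii) a sequence of marks is bounded if the marks vanish at bounded vectors on which the forms are at most $-\delta^2$, for a fixed $\delta>0$.

Pass to a subsequence so that, for each of the $2k+2$ kinds of coloured label, either the $c_i$ have a convergent sequence of marks of that kind, or such marks have no bounded subsequence. Let $\eta_i^1,\dots,\eta_i^d$ be the convergent sequences, one for each kind of the first sort.

For large $i$ these marks are pairwise compatible, by (i). They have distinct colours, since otherwise Lemma 1(b) would give bounded centres.

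Call a cell *near* if it is obtained from $c_i$ by crossing only walls among the $\eta_i^j$. By Lemma 3, the $\eta_i^j$ are pairwise compatible marks of every near cell. The form of a near cell is
$$Q-\theta\sum_{j\in J}s_j(\eta_i^j)^2$$
for some $J\subset\{1,\dots,d\}$. So these forms are bounded, and the subsequential limits of the associated forms $q_c$ make up a *finite* set $\mathcal Q$ of Lorentzian forms on $V$.

*Step 2: only near cells occur.* Fix $\delta,R>0$. We claim that for large $i$, every segment in $C_i$ from $p$, of length at most $R$ and with $\varphi_i\ge\delta$ on it, meets only tiles of near cells.

Otherwise, for infinitely many $i$, some near cell has a wall $\zeta_i\notin\{\eta_i^1,\dots,\eta_i^d\}$ passing through a point of such a segment. The lift of this point to $E$ is obtained by orthogonal projection to $e^\perp$, so it is bounded. By (ii), $\zeta_i$ is bounded. By (i), it is eventually compatible with all the $\eta_i^j$. There are two cases.

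- If $\zeta_i$ has the colour of some $\eta_i^j$, their labels differ by Lemma 1(a). Then Lemma 1(b) gives a bounded centre compatible with all the $\eta_i^j$. Reversing the crossings and using Lemma 3(b), we find that it is a centre of $c_i$. This is impossible.
- Otherwise, the same reversal shows that $\zeta_i$ is a mark of $c_i$. It is bounded and has a new colour, contrary to the choice of subsequence.

This proves the claim. Since $\varphi_i$ is concave, the claim has the following consequence, also along subsequences:
$$\text{if } p_i'\in C_i,\ p_i'\to p' \text{ and } \varphi_i(p_i')\to\delta>0,\text{ then } q(p')=-\delta^2\text{ for some }q\in\mathcal Q. \tag{7}$$

*Step 3: the limiting boundary.* Let $T=\ker d\varphi_i(p)$. This is the hyperplane orthogonal to $p$ for $q_{c_i}$, so it does not depend on $i$. By concavity, $\varphi_i\le1$ on $C_i\cap(p+T)$.

Consider unit vectors $w_i\to w$ in $T$, along any subsequence. Let $\tau_i\in(0,\infty]$ be the time at which the ray $p+tw_i$ leaves $C_i$, and suppose $\tau_i\to\tau\in[0,\infty]$. Concavity gives
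$$\varphi_i(p+tw_i)\ge1-t/\tau_i\qquad(0\le t<\tau_i).$$

Suppose $\tau=\infty$. Then $\varphi_i(p+tw_i)\to1$ for every $t\ge0$. By (7), some $q\in\mathcal Q$ satisfies $q(p+tw)=-1$ for infinitely many $t$. So $q(p)=-1$ and $q(p,w)=q(w)=0$, which is impossible for a Lorentzian form. Hence $\tau<\infty$.

Let $\delta\in(0,1)$. By Proposition 7, the function $\varphi_i(p+tw_i)$ takes the value $\delta$, necessarily at some $t\in[(1-\delta)\tau_i,\tau_i]$. By (7),
$$q(p+tw)=-\delta^2\quad\text{for some } q\in\mathcal Q \text{ and some } t\in[(1-\delta)\tau,\tau].$$
As $\mathcal Q$ is finite and $\delta$ is arbitrary, this rules out $\tau=0$. Letting $\delta\to0$, we also get $q(p+\tau w)=0$ for some $q\in\mathcal Q$.

It follows that, for large $i$, the plane sections $C_i\cap W_i\cap(p+T)$ are uniformly bounded and contain discs of a fixed radius about $p$. As bounded sections of simplicial cones, they are triangles. A subsequence converges to a nondegenerate triangle in $p+T$, and each boundary point of this triangle is null for some $q\in\mathcal Q$.

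One of these forms vanishes at infinitely many points of an edge. It therefore vanishes on the $2$-dimensional subspace spanned by that edge. A Lorentzian form has no such subspace, and this is the desired contradiction. ∎

Now fix $N\ge\max\{3,\ N(D_0),\ D_1,\ N(D_1+1)\}$.

**Proposition 12.** *Every flat of $\Omega$ is contained in a standard flat.*

*Proof.* Let $Z\subset C$ be the cone over a flat. Every point of $Z$ lies in a $3$-dimensional simplicial section of $C$. To see this, write the point as a positive combination of the generators of $Z$ and group the terms into three nonempty blocks. So Proposition 11 applies at every point of $Z$.

Choose $p_0\in Z$, a tile $(c,P)$ containing it, and a centre $\xi$ of $c$ of size at most $D_1$ at $p_0$. Consider a segment in $Z$ from $p_0$ on which $\xi$ has size at most $D_1+1$. By Lemma 8, $\xi$ is a centre of every cell met by this segment.

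At each point of the segment, Proposition 11 provides a centre of size at most $D_1$. It is compatible with $\xi$ by Lemma 2(b), and so it equals $\xi$ by Lemma 1(a). Thus $\xi$ has size at most $D_1$ on the segment. By continuity, $\xi$ has size at most $D_1$ on all of $Z$, and Lemma 8 applies throughout $Z$.

In the coordinates of Section 4, we have $|x|\le D_1\varphi$ on $Z$, and
$$\sum_a(Y_a-x)^2+|z|^2=r_mx^2-\varphi^2\le(k+1)D_1^2\varphi^2 .$$
For $b\notin A$, the integer $m_b$ stays bounded on $Z$. Hence the linear functions $y_b$, for $b\notin A$, and $z$ are bounded on $Z$ by a constant multiple of $\varphi$.

By Proposition 7, these functions vanish on the relative boundary of $Z$. That boundary spans the same subspace as $Z$, so $Z\subset U$. In particular $p_0\in P\cap U$ and $|A|\ge3$, so $\mathbb P(C\cap U)$ is a standard flat containing the given one. ∎

## 6. Proof of the Theorem

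**Part (2).** By Proposition 12, every maximal flat is standard. Now apply Corollary 10.

**Part (1).** The flats lie in countably many projective subspaces of dimension at most $k<n$, so they do not cover $\Omega$. Since flats exist, $\Omega$ is not homogeneous, and in particular not symmetric.

Suppose $C=C'\oplus C''$ nontrivially, with $\dim C'\ge2$. Each point $p'+p''$ of $C$ lies in the sum of the ray through $p''$ and a $2$-dimensional section of $C'$ through $p'$. This sum is the cone over a flat, so flats would cover $\Omega$. Hence $\Omega$ is irreducible.

By Benoist's theorem [Be1], a subgroup of $\mathrm{SL}_{n+1}(\mathbb R)$ that divides an irreducible non-symmetric properly convex set is Zariski dense.

**Part (3).** Every finitely generated linear group over $\mathbb C$ has a neat subgroup of finite index [Ra, Theorem 6.11]. Replace $\Gamma$ by such a subgroup; this does not affect parts (1) and (2). Now no ratio of two eigenvalues of an element of $\Gamma$ is a nontrivial root of unity.

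We use the following result of Islam and Zimmer [IZ, Theorems 1.7, 1.8 and 1.18]. Suppose $\Gamma$ divides $\Omega$ and the family of maximal flats is closed and discrete in the local Hausdorff topology. Then this family has finitely many $\Gamma$-orbits, the stabilizer of each maximal flat $S$ acts cocompactly on $S$ and is virtually $\mathbb Z^{\dim S}$, and $\Gamma$ is hyperbolic relative to the stabilizers of a set of orbit representatives.

A locally finite family is closed and discrete, so this result applies. By neatness, the stabilizer of $S$ fixes every vertex of $S$. It acts faithfully on $S$, because $\Gamma$ acts freely on $\Omega$. It is therefore a lattice in the positive diagonal group of $S$, and so is isomorphic to $\mathbb Z^{\dim S}$. ∎
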